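# A p-adic period theorem for abelian varieties, and the poles of magnetic modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an abelian variety over $\overline{\mathbb Q}$ with good reduction at a place above $p$. We determine which algebraic de Rham classes of $A$ vanish on a given abelian subvariety of the reduction. This is a crystalline analogue of Wüstholz's theorem on abelian periods. It implies that an endomorphism of the reduction with an algebraic matrix lifts, up to a multiple, to characteristic zero. It also gives the transcendence of Katz's $p$-adic $E_2$ at ordinary non-CM curves, of $\Gamma_p(1/3)$ for odd $p\equiv2\pmod 3$, and of $\Gamma_p(1/4)$ for $p\equiv3\pmod 4$. We deduce that magnetic modular forms have nonzero residues only at CM points. The new tool is a Schwarz lemma on the universal vector extension, in which the Hodge–Tate map replaces the period lattice.

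## 1. Introduction

Li and Zemel [LZ], building on Borcherds, extended the Shimura lift to weakly holomorphic forms. Their lifts are meromorphic modular forms with poles at CM points. Such lifts have since been used to prove that certain meromorphic forms are *magnetic*, meaning that the $n$-th Fourier coefficient is divisible by a power of $n$ [LN, PZ].

Bönisch, Duhr and Maggio conjectured that the CM points are unavoidable: a magnetic form should have nonzero residues only there [BDM, §4.2]. In §6 we reduce this to a transcendence problem for crystalline Frobenius. That problem belongs to the $p$-adic period conjecture of André [An] and Ancona–Frăţilă [AF], which is our main subject.

**Notation.** Fix a prime $p$ and an embedding $\overline{\mathbb Q}\subset C=\mathbb C_p$, with $|p|=1/p$. Let $\mathcal O$ be the ring of integers of $C$ and $\mathbb F$ its residue field. For abelian varieties $A/\overline{\mathbb Q}$ and $Z/\mathbb F$, put
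$$H(A)=H^1_{\rm dR}(A/\overline{\mathbb Q}),\qquad H_{\rm cr}(Z)=H^1_{\rm cris}(Z/W(\mathbb F))\otimes C.$$
If $A$ has good reduction $A_0$, then $H(A)\otimes C=H_{\rm cr}(A_0)$ canonically [BO]. We write $\operatorname{Hom}^0=\operatorname{Hom}\otimes\mathbb Q$, and likewise $\operatorname{End}^0$.

### Previous results

Over $\mathbb C$, Schneider proved the transcendence of beta values [Sc], Masser found all linear relations among the periods of an elliptic curve [Ma], and Wüstholz treated all abelian varieties [Wü]. The known $p$-adic analytic subgroup theorem [FP] concerns logarithms of algebraic points, since the $p$-adic exponential has no periods. The algebraicity criteria of Bost [Bo] and Tang [Tan] use Frobenius at infinitely many primes.

At a single prime, much less was known.

* Ancona and Frăţilă proved an upper bound for the transcendence degree of André's periods and conjectured that it is attained. The only nontrivial case recorded as known is that of Kummer motives, that is, $p$-adic logarithms [Anc, §7], [MS, §1].
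* They asked whether an endomorphism of $A_0$ that preserves $H(A)$ lifts up to isogeny [AF, Question 3.4].
* Ancona names supersingular elliptic curves as the first interesting open case, and singles out the transcendence of $\Gamma_p(1/3)$ for $p\equiv2\pmod3$ [Anc, Remark 7.15].
* Katz's $E_2$ is algebraic at ordinary CM curves [K2]. At non-CM curves over $\overline{\mathbb Q}$, even its nonvanishing is posed as open in [SB, Question 8.13]. Its transcendence is obtained in [Mo] under the period conjecture.

### New results

**Theorem A.** *Let $A/\overline{\mathbb Q}$ be an abelian variety with good reduction, and let $f:Z\to A_0$ be a homomorphism of abelian varieties over $\mathbb F$. Suppose $\xi\in H(A)$ satisfies $f^*\xi=0$. Then there is a quotient $\kappa:A\to A'$ over $\overline{\mathbb Q}$ such that*
$$\xi\in\kappa^*H(A')\qquad\text{and}\qquad \kappa_0\circ f=0.$$
*Consequently, the following map is injective:*
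$$H(A)\otimes_{\operatorname{End}^0(A)}\operatorname{Hom}^0(Z,A_0)\longrightarrow H_{\rm cr}(Z),\qquad \xi\otimes f\longmapsto f^*\xi. \tag{1}$$

**Theorem B.** *Let $A$ and $B$ be abelian varieties over $\overline{\mathbb Q}$ with good reduction.*

1. *If $f:B_0\to A_0$ satisfies $f^*H(A)\subset H(B)$, then $mf$ lifts to a homomorphism $B\to A$ for some integer $m\ge1$. If $A$ is simple, it suffices that $f^*\xi\in H(B)$ for one nonzero $\xi\in H(A)$.*
2. *Let $A_0$ be ordinary. The unit root subspace of $H(A)\otimes C$ is defined over $\overline{\mathbb Q}$ if and only if $A$ has CM. In particular, if $A$ is an elliptic curve without CM and $\omega\neq0$ is an invariant differential over $\overline{\mathbb Q}$, then Katz's $E_2(A,\omega)$ is transcendental.*
3. *Let $A$ be an elliptic curve with supersingular reduction. Choose a basis of $H_{\rm cr}(A_0)$ in which $\operatorname{End}(A_0)$ acts by algebraic matrices. The four coordinates of a basis of $H(A)$ span a $\overline{\mathbb Q}$-vector space of dimension $2$ if $A$ has CM, and of dimension $4$ otherwise.*

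Part 1 answers the question of Ancona–Frăţilă in every dimension. Part 2 answers the question in [SB]. Part 3 is an analogue of Masser's theorem.

Next let $\Gamma_p$ be Morita's gamma function, put $B_p(a,b)=\Gamma_p(a)\Gamma_p(b)/\Gamma_p(a+b)$, and write $\langle x\rangle$ for the fractional part of $x$.

**Theorem C.** *Let $p$ be odd and prime to $N$. Let $a,b\in\frac1N\mathbb Z$ with $a,b,a+b\notin\mathbb Z$, and put*
$$\Phi=\{t\in(\mathbb Z/N)^\times:\langle ta\rangle+\langle tb\rangle<1\}.$$
*Then $B_p(a,b)$ is algebraic if and only if $p\Phi=\Phi$. In particular, $\Gamma_p(1/3)$ is transcendental if $p\equiv2\pmod3$, and $\Gamma_p(1/4)$ is transcendental if $p\equiv3\pmod4$.*

For $p\equiv1$ modulo $3$, respectively $4$, these two gamma values are algebraic by Gross–Koblitz [GK].

Finally, let $f=\sum a_nq^{n/N}$ be a modular form of weight $k\ge2$ on $\Gamma(N)$, meromorphic on the upper half-plane and at the cusps. Call $f$ *magnetic of depth $d\ge1$* if, for some integer $M\geq1$, we have $a_n\in n^d\,\overline{\mathbb Z}[1/M]$ for all $n$. This includes the definition in [BDM].

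**Theorem D.** *Let $f$ be magnetic of weight $k$ and depth $d$. Let $\tau_0$ be a point of the upper half-plane at which*
$$R(X)=\operatorname{Res}_{\tau=\tau_0}f(\tau)(X-\tau)^{k-2}\,d\tau$$
*is a nonzero polynomial. Then $\tau_0$ is a CM point, and $(X-\overline{\tau}_0)^d$ divides $R$. In particular, every pole of $f$ of order less than $k$ in the upper half-plane is a CM point.*

**Scope.** We do not prove the algebraic independence predicted in [AF], or the other conjectures of [BDM]. The conjectures of [AF] carry a ramification hypothesis, prompted by André's discussion of the ramified CM case [An, I.4.6.4, I.5.3]. No such hypothesis enters our proof. Our statements concern the linear action of homomorphisms of reductions, and not the semilinear action of the Weil group.

## 2. Three known results

Let $A$ have dimension $g\geq 1$. Let $\mathcal A$ be a model of $A$ as an abelian scheme over the ring of integers $\mathfrak o$ of a finite extension of $\mathbb Q_p$. We enlarge $\mathfrak o$ when needed. Let $\pi:\mathcal E\to\mathcal A$ be the universal vector extension. Its Lie algebra is dual to $H^1_{\rm dR}(\mathcal A)$. We use the following notation.

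* $\mathfrak X$ is the $p$-adic completion of $\mathcal E_{\mathcal O}$.
* $V^\circ\cong\mathcal O^g$ is the kernel of $\mathcal E(\mathcal O)\to\mathcal A(\mathcal O)$, and $V=V^\circ\otimes C$.
* $\mathcal T$ is the prime-to-$p$ torsion subgroup of $\mathcal E(\mathcal O)$. It maps isomorphically onto the prime-to-$p$ torsion of $A_0(\mathbb F)$.

**(F1) The universal extension is crystalline** ([MM, II §1]; see also [BBM, BO]). *Let $f\in\operatorname{End}(A_0)$. After multiplying $f$ by a power of $p$, there is an endomorphism $\phi$ of the formal group scheme $\mathfrak X$ whose reduction lies over $f$, and whose differential is the transpose of $f^*$.*

We recall the construction. By Drinfeld's rigidity lemma [K3, §1.1], a $p$-power multiple of $f$ lifts modulo $p^2$. The scheme $\mathcal E$ classifies rigidified, algebraically trivial line bundles with integrable connection on $\mathcal A^\vee$. Pull these back by local lifts of $f^\vee$. Two lifts agree modulo $p^2$, so the Taylor series of the connection converges and glues the pullbacks.

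**(F2) Hodge–Tate surjectivity.** *The group $\Lambda=V^\circ\cap\bigcap_{j\ge0}p^j\mathcal E(\mathcal O)$ spans $V$ over $C$.*

Indeed, let $(P_j)$ lie in the Tate module $T_pA$, and lift $P_j$ to $y_j\in\mathcal E(\mathcal O)$. The elements $p^jy_j\in V^\circ$ are well defined modulo $p^jV^\circ$ and converge to an element of $\Lambda$. Up to sign, the resulting map $T_pA\to V$ is the Hodge–Tate map [MM, I §2], [C1]. Its image spans $V$ by Tate's theorem [Tat, §4].

**(F3) Philippon's zero estimate** [Ph, Théorème 2.1]. *Let $G\subset\mathbb P^m_{\mathbb C}$ be a connected commutative algebraic group of dimension $n$. There is a constant $c_G$, depending only on $G$ and its embedding, with the following property. Let $W\subset\operatorname{Lie}G$ be a subspace and $\Sigma\subset G$ a finite subgroup. Suppose a form of degree $L$, not identically zero on $G$, vanishes to order at least $nT+1$ along $W$ at every point of $\Sigma$. Then there is a connected algebraic subgroup $G'\ne G$ with*
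$$\binom{T+r}{r}\,\#\big((\Sigma+G')/G'\big)\le c_G\,L^{\,n-\dim G'},\qquad r=\dim W/(W\cap\operatorname{Lie}G').$$

## 3. A Schwarz lemma on the universal extension

If $s$ is a section of a line bundle on $\mathfrak X$ and $x\in\mathcal E(\mathcal O)$, then $|s(x)|\le1$ is well defined, using any local trivialization.

**Proposition 1.** *Let $\mathcal N$ be a line bundle on $\mathfrak X$. There is a constant $\gamma>0$ with the following property. Let $L\ge1$ and $T\ge L/\gamma$ be integers, and let $s\in H^0(\mathfrak X,\mathcal N^{L})$ vanish to order at least $T$ at the origin. Then*
$$|s(x)|\le\exp\!\big(-\gamma\,T\sqrt{T/L}\,\big)\qquad\text{for all }x\in\mathcal T.$$

The usual Schwarz lemma on a fixed disc gives only a bound $e^{-cT}$. The extra factor $\sqrt{T/L}$ in the exponent is what makes the transcendence argument work.

*Proof.* **Step 1: larger models.** By (F2), choose a basis $e_1,\dots,e_g$ of $V$ contained in $\Lambda$. Put $V_j=p^{-j}\bigoplus_i\mathcal Oe_i$, and fix $c\ge0$ with $V^\circ\subset V_c$.

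For $j\ge c$, let $\mathcal E_j$ be the pushout of $\mathcal E_{\mathcal O}$ along $V^\circ\to V_j$, and let $\mathfrak X_j$ be its $p$-adic completion. The $\mathcal E_j$ are vector extensions of $\mathcal A_{\mathcal O}$ with a common generic fibre, and $\mathcal E_j(\mathcal O)=\mathcal E(\mathcal O)+V_j$. There are natural homomorphisms $\mathcal E_{\mathcal O}\to\mathcal E_c\to\mathcal E_{c+1}\to\cdots$.

For $j>c$ we have $V^\circ\subset pV_j$, so the special fibre of $\mathcal E_j$ is the product group $A_0\times\mathbb G_a^g$. A point $y+p^{-j}\sum a_ie_i$, with $y\in\mathcal E(\mathcal O)$ and $a\in\mathcal O^g$, reduces to $(\overline{\pi(y)},\bar a)$.

Given $a\in\mathbb Z^g$, the definition of $\Lambda$ provides $y\in\mathcal E(\mathcal O)$ with $p^jy=\sum a_ie_i$. The point $p^{-j}\sum a_ie_i-y$ is killed by $p^j$. Hence:

$(*)$ For $j>c$, every element of $\mathbb F_p^g$ is the second coordinate of the reduction of a $p^j$-torsion point of $\mathcal E_j(\mathcal O)$.

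**Step 2: norms and degrees.** The special fibre of $\mathfrak X$ is an affine-space bundle over the smooth variety $A_0$. So the reduction of $\mathcal N$ is $\pi^*\mathcal M$ for a line bundle $\mathcal M$ on $A_0$. Fix a very ample class $\Theta$ on $A_0$ and put $\delta=\max(1,\mathcal M\cdot\Theta^{g-1})$. Let $n$ be the largest integer with
$$2\delta p^{2n}L\le T. \tag{2}$$
If $\gamma$ is small enough, then $n>c$.

Since $p^nV_n\subset V^\circ$, multiplication by $p^n$ extends to a homomorphism $\mu:\mathcal E_n\to\mathcal E_{\mathcal O}$. Put $t=\mu^*s$, and pull it back to each $\mathfrak X_j$ with $c\le j\le n$. On each special fibre, the line bundle of which $t$ is a section is the pullback of $\mathcal M_n=[p^n]^*\mathcal M^L$. As $p^n\mathcal T=\mathcal T$, it suffices to bound $t$ on $\mathcal T$. We may assume $t\ne0$.

Choose an affine open formal subscheme $\mathfrak U$ of the completion of $\mathcal A_{\mathcal O}$ that contains the origin, and on whose special fibre $\mathcal M_n$ is trivial. Choose a section $\sigma:\mathfrak U\to\mathfrak X$ of $\pi$ with $\sigma(0)=0$. Writing points as $\sigma(u)+\sum w_ie_i$, we have
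$$\mathfrak X_j|_{\mathfrak U}=\operatorname{Spf}\ \mathcal O(\mathfrak U)\langle p^jw_1,\dots,p^jw_g\rangle.$$
The trivialization of $\mathcal M_n$ lifts to a trivialization of $\mu^*\mathcal N^L$ on the affine formal scheme $\mathfrak X_n|_{\mathfrak U}$. So we can expand
$$t=\sum_\alpha t_\alpha w^\alpha,\qquad t_\alpha\in\mathcal O(\mathfrak U)[1/p].$$
For $c\le j\le n$, put
$$\|t\|_j=\max_\alpha\|t_\alpha\|\,p^{j|\alpha|},$$
where $\|t_\alpha\|$ is the supremum norm. Let $d_j$ be the largest $|\alpha|$ at which this maximum is attained.

The formal scheme $\mathfrak X_j$ is smooth with irreducible special fibre. Hence the supremum norm of $t$ is the same on all its nonempty open formal subschemes, and equals $\|t\|_j$. Dividing $t$ by a constant of absolute value $\|t\|_j$ gives an integral section on all of $\mathfrak X_j$ with nonzero reduction $\bar t_j$. In the fibre coordinates $p^jw$, this reduction is a polynomial of degree $d_j$.

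**Step 3: $d_c\ge T/2$.** Changing the local section $\sigma$ only translates the fibre coordinates by functions on the base. So the coefficients of $\bar t_c$ in the top degree $d_c$ do not depend on $\sigma$, and they extend to global sections of $\mathcal M_n$.

One of these sections is nonzero. Its order of vanishing at the origin is at most the degree of its divisor, which is
$$\mathcal M_n\cdot\Theta^{g-1}\le\delta p^{2n}L\le T/2.$$
Thus $\bar t_c$ vanishes to order at most $d_c+T/2$ at the origin. It also vanishes to order at least $T$ there, because $t$ does. Hence $d_c\ge T/2$.

**Step 4: $d_{j+1}\ge p\,d_j$ for $c\le j<n$.** If $|\alpha|<d_j$, then
$$\|t_\alpha\|\,p^{(j+1)|\alpha|}\le\|t\|_j\,p^{|\alpha|}<\|t\|_j\,p^{d_j}\le\|t\|_{j+1}.$$
So $\bar t_{j+1}$ contains no monomial of degree less than $d_j$. That is, it vanishes to order at least $d_j$ along $A_0\times\{0\}$.

The $p^{j+1}$-torsion points of $\mathcal E_{j+1}(\mathcal O)$ are killed by $\mu$. Translation by them therefore preserves $t$ together with its line bundle, and their reductions preserve the divisor of $\bar t_{j+1}$. By $(*)$, the section $\bar t_{j+1}$ vanishes to order at least $d_j$ along $A_0\times\{a\}$ for every $a\in\mathbb F_p^g$.

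For a nonzero polynomial $P$ in $g$ variables over a field, and a finite subset $S$ of that field, the Schwartz–Zippel lemma with multiplicities [DKSS] says
$$\sum_{a\in S^g}\operatorname{mult}_aP\le(\deg P)\,(\#S)^{g-1}.$$
Apply this to $\bar t_{j+1}$ over the function field of $A_0$, with $S=\mathbb F_p$. It gives $p^gd_j\le p^{g-1}d_{j+1}$, as claimed.

**Step 5: conclusion.** By Steps 3 and 4 and the maximality of $n$ in (2),
$$d_{n-1}\ge p^{\,n-1-c}\,\frac T2\ge p^{-c-2}\,\frac T2\sqrt{\frac{T}{2\delta L}}.$$
Since $t$ is integral on $\mathfrak X_n$, we have $\|t\|_n\le1$. So for $x\in\mathcal T$,
$$|t(x)|\le\|t\|_{n-1}\le p^{-d_{n-1}}\|t\|_n\le p^{-d_{n-1}}.$$
This proves the proposition. ∎

## 4. Proof of Theorem A

We use Baker's method on a group variety, as developed by Wüstholz and Philippon. Proposition 1 replaces the complex Schwarz lemma.

### 4.1. Set-up

By Poincaré reducibility, $f(Z)$ is the image of an endomorphism of $A_0$. Both the hypothesis and the conclusion of the first assertion depend only on this image. So we may assume that $Z=A_0$ and that $f$ has a lift $\phi$ as in (F1). We may also assume $\xi\ne0$.

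Let $E$ be the universal vector extension of $A$ over $\overline{\mathbb Q}$. View $\xi$ as a linear form on $\operatorname{Lie}E$. The hypothesis says $\xi\circ d\phi=0$.

Let $E_\xi$ be the largest connected algebraic subgroup of $E$ whose Lie algebra lies in $\ker\xi$. It exists because the sum of two such subgroups is another. By uniqueness and descent, it remains the largest after extending scalars to $\mathbb C$. Put
$$G=E/E_\xi,\qquad W=\ker\xi/\operatorname{Lie}E_\xi,\qquad n=\dim G\ge1.$$
Then $W$ is a hyperplane in $\operatorname{Lie}G$, and $W_{\mathbb C}$ contains the Lie algebra of no nonzero connected algebraic subgroup of $G_{\mathbb C}$.

Let $\psi$ be $\phi$ followed by the projection to $G$. It is an analytic homomorphism on the generic fibre of $\mathfrak X$, and $d\psi$ has image in $W\otimes C$. The points of $\psi(\mathcal T)$ are torsion, hence algebraic.

**Claim.** *The group $\psi(\mathcal T)$ is finite.*

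Embed $G$ in $\mathbb P^m$ over a number field, with coordinates $X_0,\dots,X_m$. Arrange that $X_0(0)\ne0$ and that $X_1/X_0,\dots,X_n/X_0$ are algebraically independent on $G$.

The pullback of $\mathcal O(1)$ to the generic fibre of $\mathcal E$ extends to a line bundle on the regular scheme $\mathcal E$. After multiplication by a common power of $p$, the $X_i$ extend to sections of it. Pulling back by $\phi$ gives a line bundle $\mathcal N$ on $\mathfrak X$ and sections $s_0,\dots,s_m$ with
$$\psi(y)=(s_0(y):\dots:s_m(y))\qquad(y\in\mathcal E(\mathcal O)).$$

Let $P$ be a form of degree $L$ that vanishes to order at least $T\ge L/\gamma$ along $W$ at the origin. On formal groups, $\psi=\exp_G\circ\, d\psi\circ\log$. So $P(s_0,\dots,s_m)$ vanishes to order at least $T$ at the origin of $\mathfrak X$.

For each $x\in\psi(\mathcal T)$, fix algebraic homogeneous coordinates $\mathbf x$. Proposition 1 gives
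$$|P(\mathbf x)|\le|P|\;c_x^{\,L}\exp\!\big(-\gamma T\sqrt{T/L}\,\big). \tag{3}$$
Here $|P|$ is the largest $p$-adic absolute value of a coefficient of $P$, and $c_x$ does not depend on $P$, $L$ or $T$.

If $n=1$, then $W=0$. Apply (3) to the linear forms vanishing at the origin, and let $T\to\infty$. This gives $\psi(\mathcal T)=0$. So assume $n\ge2$.

### 4.2. The auxiliary polynomial

Fix $\varepsilon>0$ with $((n+1)\varepsilon)^{n-1}\le1/(2\,n!)$. Fix a finite subgroup $\Sigma\subset\psi(\mathcal T)$. Let $L\to\infty$, and put
$$T=\lfloor\varepsilon L^{n/(n-1)}\rfloor.$$
Implied constants may depend on $\Sigma$ but not on $L$. All algebraic numbers below lie in a fixed number field. We say that a family of them has *size* $O(U)$ if a common denominator and all archimedean absolute values are at most $e^{O(U)}$.

Let $\partial_1,\dots,\partial_{n-1}$ be a basis of $W$, viewed as invariant derivations. They preserve the finitely generated coordinate ring of an affine neighbourhood of $0$ in $\{X_0\ne0\}$. The standard estimate [La, III §2] therefore applies: derivatives of order $O(T)$ of monomials of degree $O(L)$ in the $X_i/X_0$ have values at $0$ of size $O(T\log T)$.

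We seek a form $F$ of degree $L$ in $X_0,\dots,X_n$ such that
$$\partial^\alpha(F/X_0^L)(0)=0\qquad\text{for }|\alpha|<(n+1)T. \tag{4}$$
There are at least $L^n/n!$ unknown coefficients and at most half as many equations. Siegel's lemma gives a nonzero solution with coefficients of size $O(T\log T)$. By the choice of coordinates, $F$ is not identically zero on $G$.

### 4.3. Extrapolation to $\Sigma$

Choose a tuple $\mathbf S(X,Y)$ of bihomogeneous polynomials that represents addition on a neighbourhood of $\Sigma\times\{0\}$ in $G\times G$. Such tuples exist near each point. After equalizing their bidegrees, a general linear combination works at all points of this finite set. Let $a\ge1$ be the degree of $\mathbf S$ in $X$.

Following the Baker–Coates–Anderson device, put
$$F_\alpha(X)=\partial_Y^\alpha\,F\big(\mathbf S(X,Y/Y_0)\big)\Big|_{Y=\text{origin}}\qquad(|\alpha|\le nT).$$
These are forms of degree $aL$ with coefficients of size $O(T\log T)$.

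Let $x\in\Sigma$, choose $i$ with $X_i(x)\ne0$, and put $\tilde F=F/X_i^L$. For $(x',y)$ near $(x,0)$, the function $F(\mathbf S(X/X_i,Y/Y_0))$ is a unit times $\tilde F(x'+y)$. By Leibniz's rule, near $x$ we have
$$F_\alpha/X_i^{aL}=\sum_{\beta\le\alpha}u_{\alpha\beta}\,\partial^\beta\tilde F, \tag{5}$$
where the $u_{\alpha\beta}$ are regular at $x$ and $u_{\alpha\alpha}(x)\ne0$.

By (4) and (5), each $F_\alpha$ vanishes to order at least $T$ along $W$ at the origin. Since $T/L\asymp T^{1/n}$, inequality (3) gives a constant $c'>0$ with
$$\log|F_\alpha(\mathbf x)|\le-c'\,T^{1+1/(2n)}+O(T\log T)\qquad(x\in\Sigma).$$

On the other hand, $F_\alpha(\mathbf x)$ has size $O(T\log T)$. If it is nonzero, the product formula gives $\log|F_\alpha(\mathbf x)|\ge-O(T\log T)$. So for large $L$, all the $F_\alpha(\mathbf x)$ vanish. By (5) and induction on $|\alpha|$, the form $F$ vanishes to order at least $nT+1$ along $W$ at every point of $\Sigma$.

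### 4.4. The zero estimate

Apply (F3), and let $G'$ be the resulting subgroup.

Suppose $G'\ne0$. Then $\operatorname{Lie}G'$ is not contained in the hyperplane $W_{\mathbb C}$, so $r=n-\dim G'\ge1$. We get $T^r\le r!\,c_GL^r$, which is false for large $L$.

Hence $G'=0$ and $r=n-1$. Letting $L\to\infty$ gives
$$\#\Sigma\le(n-1)!\;c_G\,\varepsilon^{1-n}.$$
This bound is independent of $\Sigma$. A torsion abelian group whose finite subgroups have bounded order is finite, so the Claim follows.

### 4.5. End of the proof

Let $B\subset A$ be the image of $E_\xi$, and let $\kappa:A\to A'=A/B$ be the quotient map. The map $E\to A'$ factors through $G$. By the Claim, $\phi(\mathcal T)$ has finite image in $A'$. Reducing, we see that $\kappa_0f$ has finite image on the prime-to-$p$ torsion of $A_0$. That torsion is Zariski dense, so $\kappa_0f=0$.

The group $E_\xi$ is a vector extension of $B$. So the universal extension $E_B$ of $B$ maps to it over $B$. The composite $E_B\to E_\xi\subset E$ is the functorial map, because $\operatorname{Hom}(E_B,\mathbb G_a)=0$. Thus $\xi$ restricts to zero in $H(B)$, which means $\xi\in\kappa^*H(A')$. This proves the first assertion.

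For (1), suppose $\sum_{i=1}^lf_i^*\xi_i=0$, and clear denominators in the $f_i$. Apply the first assertion to $f=(f_i):Z\to A_0^l$ and $\xi=(\xi_i)\in H(A^l)$. The resulting quotient of $A^l$ splits up to isogeny. This gives an idempotent $e\in M_l(\operatorname{End}^0A)$ with $e^*\xi=\xi$ and $ef=0$. In matrix notation,
$$\sum_i\xi_i\otimes f_i=(e^*\xi)\otimes f=\xi\otimes ef=0.\qquad∎$$

## 5. Proofs of Theorems B and C

Put $H=H(A)$ and
$$D=\operatorname{End}^0(A)\otimes\overline{\mathbb Q}\ \subset\ D_0=\operatorname{End}^0(A_0)\otimes\overline{\mathbb Q}.$$
Write pullback as a right action, $\xi u=u^*\xi$. By (1), the map $H\otimes_DD_0\to H\otimes C$ is injective.

Since $\operatorname{End}^0(A)$ is semisimple, there is a retraction $\rho:\operatorname{End}^0(A_0)\to\operatorname{End}^0(A)$ of left $\operatorname{End}^0(A)$-modules. Extend it linearly to $D_0\to D$.

**Lemma 2.** *If $\xi\in H$ and $u\in D_0$ satisfy $\xi u\in H$, then $\xi u=\xi\rho(u)$.*

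*Proof.* Injectivity gives $\xi\otimes u=\xi u\otimes1$. Apply $1\otimes\rho$. ∎

### Proof of Theorem B

**Part 1.** View $f$ as an endomorphism $u$ of $A_0\times B_0$, and apply Lemma 2 to $A\times B$. Let $h\in\operatorname{Hom}^0(B,A)$ be the corresponding component of $\rho(u)$. Then $(f-h_0)^*\xi=0$ for every $\xi\in H(A)$ with $f^*\xi\in H(B)$.

If this holds for all $\xi$, then $f=h_0$, because crystalline cohomology is faithful. Now suppose it holds for one $\xi\ne0$ and that $A$ is simple. Apply Theorem A to a multiple of $f-h_0$. The quotient $A'$ is nonzero, so $\kappa$ is an isogeny, and again $f=h_0$.

**Part 2.** Let $\mathrm{Fr}$ be the Frobenius endomorphism of $A_0$ over a sufficiently large finite field. It is central and semisimple in $D_0$. The unit root subspace is the sum of its eigenspaces whose eigenvalues are $p$-adic units. So it is the image of an idempotent $e\in\overline{\mathbb Q}[\mathrm{Fr}]$. As $A_0$ is ordinary, it is complementary to the Hodge subspace $\mathrm{Fil}^1$.

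Suppose $A$ has CM. Its CM algebra is its own commutant in $\operatorname{End}^0(A_0)$, and so contains $\mathrm{Fr}$. Then $e\in D$, and the unit root subspace is defined over $\overline{\mathbb Q}$.

Conversely, suppose that this subspace is $U\otimes C$ with $U\subset H$. Then $U$ is a $D$-submodule. Since $D$ is semisimple, $U\otimes_DD(1-e)$ embeds in $H\otimes_DD_0$. Its image in $H\otimes C$ is zero, so
$$U\otimes_DD(1-e)=0.$$
Hence each primitive central idempotent $z_i$ of $D$ satisfies $Uz_i=0$ or $z_i(1-e)=0$. Let $z$ be the sum of those satisfying the second condition. Then $U=Uz\subset Hz\subset U$, so $U=Hz$.

The subspaces $Hz$ and $H(1-z)$ are each other's only $D$-stable complement. Therefore $\mathrm{Fil}^1=H(1-z)$. After embedding $\overline{\mathbb Q}$ in $\mathbb C$, it follows in the same way that
$$H^{1,0}=H_{\mathbb C}(1-z),\qquad H^{0,1}=H_{\mathbb C}\,z=U_{\mathbb C}. \tag{6}$$
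So the Hodge cocharacter takes values in the torus of units of the centre of $\operatorname{End}^0(A)$. This torus is defined over $\mathbb Q$, so it contains the Mumford–Tate group. Thus $A$ has CM.

For $y^2=4x^3-g_2x-g_3$ and $\omega=dx/y$, the unit root line is spanned by $x\omega-\frac1{12}E_2(A,\omega)\,\omega$ [K2], [SB, §2]. This gives the last assertion.

**Part 3.** In the chosen basis, $D_0=M_2(\overline{\mathbb Q})$ acts on row vectors. Let $S\subset C$ be the $\overline{\mathbb Q}$-span of the four coordinates. The image of $H\otimes_DD_0$ is then $S\oplus S$. By injectivity, $2\dim S=8/\dim D$, where $\dim D$ is $2$ in the CM case and $1$ otherwise. ∎

### Proof of Theorem C

Changing $a$ or $b$ by an integer multiplies $B_p(a,b)$ by a nonzero rational number. So we regard $\chi=(a,b)$ as an element of $(\frac1N\mathbb Z/\mathbb Z)^2$.

Let $A$ be the Jacobian of the Fermat curve $x^N+y^N=1$. As $\chi$ runs over the pairs with $a,b,a+b\ne0$, the classes
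$$\omega_\chi=x^{N\langle a\rangle}\,y^{N\langle b\rangle-N}\,\frac{dx}x$$
form a basis of $H$. They are eigenvectors of $\mu_N^2$ with distinct characters. The class $\omega_\chi$ has Hodge type $(1,0)$ if $\langle a\rangle+\langle b\rangle<1$, and type $(0,1)$ otherwise. Let $e_\chi\in D$ be the projector onto its line.

Put $\chi'=p^{-1}\chi$, and let $\mathrm{Fr}$ be the Frobenius endomorphism of $A_0$ over $\mathbb F_p$. The Frobenius matrix of the Fermat curve is known [C2]:
$$\omega_{\chi'}\,\mathrm{Fr}=\lambda\,\omega_\chi,\qquad \lambda\in\overline{\mathbb Q}^{\times}\cdot B_p(a,b)^{-1}.$$

Suppose $\lambda$ is algebraic. By Lemma 2, $e_{\chi'}De_\chi\ne0$. Applying Galois automorphisms to the coefficients of $D$ gives $e_{t\chi'}De_{t\chi}\ne0$ for all $t\in(\mathbb Z/N)^\times$. The algebra $D$ acts faithfully and preserves Hodge types. So $\omega_{t\chi'}$ and $\omega_{t\chi}$ have the same type for every $t$. This says $p\Phi=\Phi$.

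Conversely, suppose $p\Phi=\Phi$. The lines spanned by the $\omega_{t\chi}$ make up a rational Hodge substructure that is one-dimensional over a cyclotomic field. Identify it with that field. The automorphism $\zeta\mapsto\zeta^p$ preserves its Hodge decomposition, so it comes from $\operatorname{End}^0(A)$. A scalar multiple $u\in D$ of it or of its inverse satisfies $\omega_\chi u=\omega_{\chi'}$. Then $\lambda$ is an eigenvalue of $u\,\mathrm{Fr}$. This element lies in the finite-dimensional $\overline{\mathbb Q}$-algebra $D_0$, so $\lambda$ is algebraic.

Finally, $\Phi=\{1\}$ both for $a=b=1/3$ and for $a=b=1/4$. The reflection formula $\Gamma_p(x)\Gamma_p(1-x)=\pm1$ gives
$$B_p(\tfrac13,\tfrac13)=\pm\Gamma_p(\tfrac13)^3,\qquad B_p(\tfrac14,\tfrac14)^2=\pm\Gamma_p(\tfrac14)^4.\qquad∎$$

## 6. Proof of Theorem D

We show that magneticity forces the residue to be divisible by the unit root line. The link between congruences for meromorphic forms and Frobenius at their poles also appears in [ALS, Bor].

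**The residue is algebraic.** Replacing $f(\tau)$ by $f(N\tau)$ and raising the level, we may assume that $f=\sum a_nq^n$ has level $\Gamma_1(N)$ with $N\ge5$. Let $Y$ be the modular curve classifying elliptic curves with an embedding of $\mu_N$. By the $q$-expansion principle, $f$ is defined over a number field $K$. So its pole $\tau_0$ gives a point $x\in Y(\overline{\mathbb Q})$ and an elliptic curve $A/\overline{\mathbb Q}$.

By the Kodaira–Spencer isomorphism, $f$ is a rational one-form on $Y$ with values in $\operatorname{Sym}^{k-2}H^1_{\rm dR}$. Trivialize this bundle formally at $x$ by the Gauss–Manin connection. We obtain a residue
$$r\in\operatorname{Sym}^{k-2}H(A).$$
Over $\mathbb C$, the invariant differential is a constant multiple of $X-\tau$, where $X,1$ denotes a real horizontal basis. So $r$ is a nonzero multiple of $R(X)$. In particular $r\ne0$. The line $H^{0,1}(A)$ is spanned by $X-\overline\tau_0$.

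**Choice of a prime.** Choose a monic polynomial $h\in K[j]$ such that $hf$ has no poles on $Y$. Every elliptic curve over a number field has infinitely many ordinary places. So we can choose $p\nmid6MN$ and an embedding $\overline{\mathbb Q}\subset\mathbb C_p$ such that $A$ has good ordinary reduction, and the zeros of $h$ on $Y$ are integral with pairwise distinct reductions.

Let $S$ be the ring of integers of a finite extension of $W(\mathbb F)[1/p]$ over which $f$, $h$ and $x$ are defined. Let $\mathbb V$ be Katz's ring of $p$-adic modular functions of level $N$ over $S$. We use two standard facts [K1], [K2, Chapter V], [K3, §§3–4].

* The ring $\mathbb V[1/p]$ contains the weakly holomorphic forms of all weights over $S[1/p]$, and it is stable under $\vartheta=q\,d/dq$. An element lies in $p^m\mathbb V$ if and only if its $q$-expansion has coefficients in $p^mS$.
* Let $1+t$ be the Serre–Tate parameter on the residue disc of $x$, divided by its value at $x$, and put $\ell=\log(1+t)$. Expansion gives a ring homomorphism $\mathbb V\to S[[t]]$ that takes $\vartheta$ to $(1+t)\,d/dt$. The canonical differential on the disc is $\omega_0+\ell\eta$, where $\omega_0,\eta$ is a horizontal basis and $\eta$ spans the unit root line. Kodaira–Spencer sends its square to $d\ell$.

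Let $\tilde f(t)$ be the expansion of $f=(hf)/h$. Then
$$r=\sum_{i=0}^{k-2}\binom{k-2}{i}\,r_i\;\omega_0^{\,k-2-i}\eta^i,\qquad r_i=\operatorname{Res}_{t=0}\tilde f\,\ell^i\,d\ell. \tag{7}$$

**The numbers $r_i$ vanish for $i<d$.** For $m\ge1$, put
$$P_m(X)=\prod_{\nu=1}^{p^m-1}\Big(1-\frac X\nu\Big)^d.$$
Then $P_m(0)=1$, and for every integer $n$,
$$n^dP_m(n)=\pm\, p^{dm}\binom n{p^m}^d.$$
Since $f$ is magnetic of depth $d$, the $q$-expansion of $P_m(\vartheta)f$ is divisible by $p^{dm}$. The element $h^{dp^m}P_m(\vartheta)f$ lies in $\mathbb V[1/p]$, and therefore in $p^{dm}\mathbb V$.

The function $h$ has nonzero reduction, and $x$ is its only zero in the residue disc. By Weierstrass preparation, its expansion is $t^e$ times a unit of $S[[t]]$, for some $e\geq1$. Hence
$$P_m(\vartheta)\tilde f\in p^{dm}\,t^{-edp^m}S[[t]]. \tag{8}$$

Let $i<d$, and assume inductively that $r_0=\dots=r_{i-1}=0$. Since $\vartheta\ell=1$, integration by parts gives
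$$\operatorname{Res}\big(P_m(\vartheta)\tilde f\big)\,\ell^i\,d\ell=\operatorname{Res}\ \tilde f\,\big(P_m(-\vartheta)\ell^i\big)\,d\ell=r_i.$$
The coefficients of $\ell^i$ in degrees at most $edp^m$ have absolute value at most $(edp^m)^i$. So (8) gives
$$|r_i|\le p^{-dm}(edp^m)^i.$$
Letting $m\to\infty$, we get $r_i=0$.

**Conclusion.** By (7), $\eta^d$ divides $r$. But $r$ is a nonzero binary form over $\overline{\mathbb Q}$, so each of its linear factors spans a line defined over $\overline{\mathbb Q}$. Thus the unit root line of $A$ is algebraic. By Theorem B(2), $A$ has CM. By (6), the line is $H^{0,1}(A)$, so $(X-\overline\tau_0)^d$ divides $R$.

Finally, if $f=\sum_n c_n(\tau-\tau_0)^n$ near $\tau_0$, then
$$R(X)=\sum_{i=0}^{k-2}(-1)^i\binom{k-2}i\,c_{-i-1}\,(X-\tau_0)^{k-2-i}.$$
So $R\ne0$ at every pole of order less than $k$. ∎
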